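# Failure of strict separation for three-dimensional Cahn–Hilliard systems with logarithmic entropy

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the strict separation property is false for the three-dimensional Cahn–Hilliard system with logarithmic entropy and $N\ge3$ components. For suitable constant mobility matrices, which can be taken arbitrarily close to the equal-mobility matrix, we construct smooth, unforced, strictly positive solutions in which one concentration vanishes at a prescribed point in finite time. The construction works in every smooth bounded domain and at every temperature. The corresponding initial data are dense in the energy space.

## 1. Introduction

Let $\Omega\subset\mathbb R^3$ be a smooth bounded domain and $\Sigma=\{c\in[0,1]^N:\sum c_i=1\}$. The $N$-component Cahn–Hilliard system is
$$
\partial_tc=\mathbf M\Delta\mu,\qquad \mu_i=-\gamma\Delta c_i+\theta\log c_i-(\mathbf Bc)_i,\qquad \partial_{\mathbf n}c=\partial_{\mathbf n}\mu=0\ \text{ on }\partial\Omega, \tag{1.1}
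$$
with $c(x,t)\in\Sigma$. Here $\gamma,\theta>0$ and $\mathbf B$ is symmetric. The mobility $\mathbf M$ is a constant symmetric positive semidefinite matrix whose kernel is spanned by $\mathbf 1=(1,\dots,1)$.

Elliott and Luckhaus [EL] proved that every datum in $H^1(\Omega;\Sigma)$ with positive mean concentrations generates a unique global weak solution, which lies in $C([0,\infty);L^2)$. This solution is *strictly separated* if
$$
\operatorname*{ess\,inf}_{\Omega\times(t_0,\infty)}\ \min_i c_i>0\qquad\text{for every }t_0>0. \tag{1.2}
$$

Separation makes the logarithm a smooth nonlinearity, and it underlies the control theory of these models. For example, Colli, Gilardi and Sprekels [CGS, Theorem 2.1] use it, for a viscous Cahn–Hilliard system, to differentiate the control-to-state map and to solve the adjoint problem. Whether it holds in three dimensions without viscosity is a long-standing question; see [W].

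**Previous results.**

- For $N=2$, separation holds in two dimensions (Miranville–Zelik [MZ]; see also [GGG]). In three dimensions it is known with viscosity or for potentials with power-type singularities [MZ], and for large times (Abels–Wilke [AW]).
- For general $N$, Gal, Grasselli, Poiatti and Shomberg [GGPS] proved separation in dimension at most two, and separation for large times in dimension three.
- In three dimensions it holds for several related models: the nonlocal equation (Poiatti [P]), multi-component conserved Allen–Cahn equations [GP], and a relaxation of the binary equation [CGM, CGGGR].

To my knowledge, (1.2) in three dimensions was undecided for every $N\ge2$. We disprove it for every $N\ge3$.

Fix an orthonormal basis $e_1,\dots,e_{N-1}$ of $\mathbf 1^\perp$ with $e_1$ a positive multiple of $(N-1,-1,\dots,-1)$. The mobility is determined by the positive definite matrix $L=(e_j\cdot\mathbf Me_k)$, and $L=I$ is the case of equal mobilities. We take
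$$
L=\begin{pmatrix}1&\varepsilon\\ \varepsilon&\kappa+\varepsilon^2\end{pmatrix}\oplus L',\qquad\kappa>0, \tag{1.3}
$$
where $L'$ is any positive definite matrix. For $N=3$ the block $L'$ is absent, and every mobility has the form (1.3) after rescaling time.

**Theorem 1.** *Let $N\ge3$ and $2\kappa^{-1/3}\notin\mathbb N$. There is $\varepsilon_0>0$, locally uniform in $\kappa$, such that the following holds for (1.3) with $0<|\varepsilon|<\varepsilon_0$, and for all $\Omega,\gamma,\theta,\mathbf B$.*

*Given $x_0\in\Omega$, $\bar c\in H^1(\Omega;\Sigma)$ and $\eta_0>0$, there are $T\in(0,\eta_0)$ and a solution $c\in C^\infty(\overline\Omega\times[0,T))$ of (1.1) such that $\|c(0)-\bar c\|_{H^1}<\eta_0$ and, for some $C>0$,*
$$
C^{-1}\le\frac{c_1(x,t)}{|x-x_0|^2+\sqrt{T-t}}\le C,\qquad c_i\ge C^{-1}\quad(i\ge2)\qquad\text{on }\overline\Omega\times[0,T). \tag{1.4}
$$

**Corollary 2.** *For every $N\ge3$ there are mobilities arbitrarily close to the equal-mobility matrix for which (1.2) fails on an $H^1$-dense set of smooth, strictly positive data. For $N=3$ this happens on an open set of mobilities whose closure contains the equal-mobility matrix.*

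*Proof.* By uniqueness, the solution in Theorem 1 coincides on $[0,T)$ with the global weak solution. So (1.2) fails for $t_0<T$. Now let $\kappa\to1$ and $\varepsilon\to0$. Openness follows from the local uniformity of $\varepsilon_0$ and rescaling of time. ∎

It follows that no viscous, nonlocal or numerical approximations converging to these solutions can be uniformly separated. Separation can also fail at the optimum of a tracking problem: if the target is such a solution, the zero control is optimal. The coefficient $\theta/c_1$ in the linearized and adjoint systems is then unbounded.

The theorem does not decide the binary case $N=2$ or the case $L=I$. It does show that no proof of separation for $L=I$ can be stable under perturbation of the mobility.

**The mechanism.** In the obstacle limit of the binary equation (compare [BE]) there are radial droplets that dissolve self-similarly. Weak cross-diffusion makes such a droplet excite a second field, which changes by the same amount at each dyadic scale. The sign of this logarithmic drift is given by an integral against the biharmonic heat kernel. Since the kernel oscillates, a suitable droplet produces the sign that drives the surrounding concentration to zero.

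Sections 2–4 turn this into an exact self-similar solution with the true logarithm. Section 5 transplants it to (1.1). That step uses two familiar ideas: finite-codimensional stability of self-similar profiles (as in [CRS]) and inner–outer gluing (as in [DPW]).

## 2. Reduction to a profile equation

Put $\delta=\varepsilon^2$ and $c^\circ=(0,\frac1{N-1},\dots,\frac1{N-1})$, and write
$$
c=c^\circ+\frac{\theta\sqrt{1-1/N}}{\gamma\delta}\sum_ju_je_j .
$$
The first coordinate of $e_1$ is $\sqrt{1-1/N}$, and that of every other $e_j$ is zero. Hence $c_1$ is a positive multiple of $u_1$. In the time variable $\gamma t$, system (1.1) becomes
$$
\partial_tu=L\Delta\big(-\Delta u+\delta\,\mathbf e\log u_1+\mathcal N(u)\big),\qquad \partial_{\mathbf n}u=\partial_{\mathbf n}\Delta u=0. \tag{2.1}
$$
Here $\mathbf e=(1,0,\dots,0)$, and $\mathcal N$ is smooth on the open convex set $\mathcal O=\{u:c_i>0\text{ for }i\ge2\}$, which contains $0$.

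We place the singularity at $(x,t)=(0,0)$ and write
$$\tau=-t,\qquad\rho=(|x|^4+\tau)^{1/4},\qquad r=|x|/\tau^{1/4}.$$
Functions of $r$ are identified with radial functions on $\mathbb R^3$.

**Proposition 3.** *Let $2\kappa^{-1/3}\notin\mathbb N$. For all small $\delta>0$, locally uniformly in $\kappa$, the equation in (2.1) with $\mathcal N=0$ has a smooth solution $u^*$ on $\mathbb R^3\times(-\infty,0)$ with*
$$
u_1^*=\tau^{1/2}U(r)\asymp\rho^2,\qquad |u^*|+\rho|\nabla u^*|\le C\rho^2(1+|\log\rho|).
$$
*All derivatives of $u^*$ stay bounded as $t\uparrow0$, locally uniformly in $x\ne0$.*

We seek $u^*=(u_1,\varepsilon z,0,\dots,0)$. The equations are then
$$
\partial_tu_1=\Delta(-\Delta u_1+\delta\log u_1+\delta g),\qquad \partial_tz=\partial_tu_1+\kappa\Delta g,\qquad g=-\Delta z. \tag{2.2}
$$
If $u_1=\tau^{1/2}U(r)$, then $\partial_tu_1=\tau^{-1/2}q[U]/r^2$, where
$$q[U]=\tfrac14r^2(rU'-2U).$$

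We first solve the linear equation for $z$. Let
$$Y=\{q:\ q(0)=0,\ q'\in L^2(0,\infty)\},\qquad\|q\|_Y=\|q'\|_2 .$$
Hardy's inequality gives $\|q/r\|_2\le2\|q\|_Y$. Let $k$ be the even Schwartz function on $\mathbb R$ with $\hat k(\xi)=e^{-\kappa\xi^4}$. It satisfies $4\kappa k'''=rk$ and $\int_{\mathbb R}k=1$. Define the *drift*
$$
D(q)=-\frac2\kappa\int_0^\infty qk\,dr ,
$$
a bounded linear functional on $Y$.

**Lemma 4.** *There is a bounded linear map $q\mapsto\zeta$ from $Y$ to the odd functions in $H^4(\mathbb R)$ such that*
$$
4\kappa\zeta'''+r\zeta=q+\kappa D(q)\qquad(r>0). \tag{2.3}
$$
*The function $\mathcal Kq:=r\zeta$ satisfies $\|\mathcal Kq\|_Y\le2\|q\|_Y$.*

*Proof.* Extend $q$ evenly and let $v=\widehat{q'}$. Define $\hat\zeta$ to be odd, with
$$
\hat\zeta(\xi)=\int_\xi^\infty e^{-\kappa(y^4-\xi^4)}\,\frac{v(y)}y\,dy\qquad(\xi>0).
$$
By density, it suffices to prove the estimates for $v\in C_c^\infty(\mathbb R\setminus\{0\})$. Hardy's inequality gives $\|\hat\zeta\|_2\le2\|v\|_2$. Moreover
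$$\xi\hat\zeta'=4\kappa\xi^4\hat\zeta-v$$
in distributions on $\mathbb R$, since the factor $\xi$ removes the jump at $0$. Multiply by $\xi^4\overline{\hat\zeta}$ and use
$$\operatorname{Re}\int\xi^5\hat\zeta'\,\overline{\hat\zeta}=-\tfrac52\int\xi^4|\hat\zeta|^2\le0 .$$
This gives $4\kappa\|\xi^4\hat\zeta\|_2\le\|v\|_2$, and hence $\|\xi\hat\zeta'\|_2\le2\|v\|_2$. These are the stated bounds.

The equation for $\hat\zeta$ says that $4\kappa\zeta'''+r\zeta-q$ is constant. Integrating against $k$ over $\mathbb R$ identifies the constant as $\kappa D(q)$. ∎

For $q\in Y$, define $G$ by $G(0)=0$ and
$$
r^2G'=D(q)\,r-4\zeta''=\frac1\kappa\int_0^r(\mathcal Kq-q). \tag{2.4}
$$
The second expression gives $|G'|\le C\|q\|_Yr^{-1/2}$. The first gives $G=D(q)\log r+O(1)$ at infinity.

**Lemma 5.** *Suppose $U\in C^2(\mathbb R^3)$ is radial, $U\asymp1+r^2$, $\Delta U$ is bounded, and $q=q[U]\in Y$. Suppose also that*
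$$
-\Delta U+\delta\log U=f,\qquad r^2(f+\delta G)'=\int_0^rq . \tag{2.5}
$$
*Then the conclusion of Proposition 3 holds.*

*Proof.* Set $u_1=\tau^{1/2}U(r)$ and $g=\frac14D(q)\log\tau+G(r)$. The first equation of (2.2) follows from (2.5).

Let $z$ be the radial solution of $-\Delta z=g$ with $z(0,t)=-2\tau^{1/2}\zeta'(0)$. By the first equality in (2.4),
$$\partial_tg=-\tau^{-1}\zeta''/r=-\Delta(\tau^{-1/2}\zeta/r).$$
Thus $\partial_tz-\tau^{-1/2}\zeta/r$ is radial and harmonic. It vanishes at $x=0$, so it is zero. The second equality in (2.4) gives $\kappa\Delta g=\tau^{-1/2}(\zeta/r-q/r^2)$. This proves the second equation of (2.2).

Since $g=D(q)\log\rho+O(1)$, radial integration gives the stated bounds. Away from $(0,0)$, both $u^*$ and $\log u_1^*$ are locally bounded up to $t=0$. Interior estimates for the constant-coefficient system
$$(\partial_t+L\Delta^2)u^*=\delta L\mathbf e\,\Delta\log u_1^*$$
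then bound all derivatives by bootstrapping. ∎

## 3. Dissolving droplets

For a profile $U$, set
$$
\mathcal IU(r)=\int_0^r\frac1{y^2}\int_0^yq[U]\;dy=\frac14\int_0^r\Big(yU(y)-\frac5{y^2}\int_0^yU(\xi)\xi^2d\xi\Big)dy .
$$
The last expression defines a bounded operator $C[0,b]\to C^1[0,b]$ for every $b$. The next lemma solves the obstacle problem that formally corresponds to $\delta=0$ in (2.5).

**Lemma 6.** *If $2\kappa^{-1/3}\notin\mathbb N$, there are $R>0$, a radial $U_0\in C^{1,1}(\mathbb R^3)$, and a function $f_0=f_0(0)+\mathcal IU_0$ such that:*

1. *$U_0>0$ and $-\Delta U_0=f_0$ for $r<R$, while $U_0=0$ for $r\ge R$;*
2. *$f_0=-m+J/r<0$ for $r\ge R$, where $m>0$ and $J=\frac54\int_0^RU_0r^2dr$;*
3. *$D(q[U_0])=-2$.*

*Proof.* Let $w=-r+r^5/240-\cdots$ be the odd entire solution of $4w'''=-rw$ with $w'(0)=-1$.

We use the classical Liouville–Green asymptotics, a case of Levinson's theorem [E]. For real $a\ne0$, the equation $y'''=ary$ has a basis of solutions with
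$$y^{(j)}=(1+o(1))\,r^{-1/3}\nu^je^{3r\nu/4}\qquad(j=0,1,2;\ r\to\infty),$$
where $\nu$ runs through the cube roots of $ar$.

The quantity $w'^2-2ww''$ equals $1$ at $r=0$ and has derivative $rw^2/2\ge0$. So $w$ is not a multiple of the decaying solution. The Schwartz function $k$ contains no growing solution. Put $\beta=\kappa^{-1/3}$ and $\vartheta(r)=\frac{3\sqrt3}8\,4^{-1/3}r^{4/3}$. Then there are $C_1,C_2>0$ and phases $\vartheta_1,\vartheta_2$ with
$$
\begin{aligned}
w^{(j)}&=C_1r^{-1/3}(r/4)^{j/3}e^{\vartheta/\sqrt3}\big[\sin(\vartheta-\vartheta_1+\tfrac{j\pi}3)+o(1)\big],\\
k^{(j)}&=C_2r^{-1/3}(r/4)^{j/3}\beta^je^{-\beta\vartheta/\sqrt3}\big[\sin(\beta\vartheta-\vartheta_2+\tfrac{2j\pi}3)+o(1)\big].
\end{aligned}
$$
The large zeros of $w$ are simple. Those with $w'>0$ form a sequence $R_n$ with $\vartheta(R_n)=\vartheta_1+2\pi n+o(1)$.

*Positivity.* Let $\Theta$ be a primitive of $4w/r^4$. It equals $2/r^2$ plus an even entire function, and its large local minima are the points $R_n$. Changing variables to $\vartheta$ gives
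$$
\Theta(R_n)-\Theta(R_{n-1})=a_n\Big(\int_{-2\pi}^0e^{y/\sqrt3}\sin y\,dy+o(1)\Big),\qquad a_n\to+\infty .
$$
The integral is negative. Hence, for large $n$, we have $\Theta>\Theta(R_n)$ on $(0,R_n)$.

For $R=R_n$, put $U_0=r^2(\Theta-\Theta(R))$ on $[0,R]$, and $U_0=0$ beyond. Then $U_0>0$ on $[0,R)$, $U_0(R)=U_0'(R)=0$, and $q[U_0]=rw$ on $[0,R]$.

*The equation.* On $[0,R]$ we have
$$(r\partial_r+2)(\Delta^2U_0+w/r)=(4w'''+rw)'/r=0 .$$
Smoothness at $0$ forces $\Delta^2U_0+w/r=0$. Thus $f_0=-\Delta U_0$ satisfies $f_0=f_0(0)+\mathcal IU_0$ on $[0,R]$, and we extend $f_0$ by this formula. For $r\ge R$ we get $r^2f_0'=-J$. Also $f_0(R)=-4w'(R)/R^2<0$. This proves 1 and 2.

*The drift.* The hypothesis excludes $\kappa=1$. Since
$$(wk''-w'k'+w''k)'=\tfrac14(\kappa^{-1}-1)\,rwk,$$
we have
$$
D(q[U_0])=-\frac8{1-\kappa}\,(w''k-w'k')(R_n).
$$
By the asymptotics, $(w''k-w'k')(R_n)$ is a positive multiple of
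$$
\operatorname{Im}\big[(1-\beta e^{2\pi i/3})\,e^{i(2\pi\beta n+\beta\vartheta_1-\vartheta_2)}\big]+o(1).
$$
Because $2\beta\notin\mathbb Z$, the sequence $e^{2\pi i\beta n}$ visits every closed arc of length $2\pi/3$ infinitely often. So both signs occur for arbitrarily large $n$. Choose $n$ with $D(q[U_0])<0$, and multiply $(U_0,f_0)$ by a positive constant to obtain 3. ∎

Fix $b\ge\max(1,4R)$ with $J/b\le m/100$. Define
$$
\Lambda(U)=\frac1{2\kappa}\int_0^bU\,(r^3k'+5r^2k)\,dr .
$$
Integration by parts gives $\Lambda(U_0)=D(q[U_0])=-2$. For $\varphi\in C[0,b]$, set
$$
I_\varphi(r)=\int_0^r\varphi y^2dy,\qquad\mathcal G\varphi(r)=\int_{\min(r,R)}^R\frac{I_\varphi(y)}{y^2}dy,\qquad\mathcal A\varphi=\varphi(0)+\Lambda(\mathcal G\varphi)+\mathcal I\mathcal G\varphi .
$$
Then $U_0=\mathcal Gf_0$, and therefore
$$(I-\mathcal A)f_0=2. \tag{3.1}$$

**Lemma 7.** *$I-\mathcal A$ is invertible on $C[0,b]$.*

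*Proof.* The operator $\mathcal A$ is compact, so it suffices to prove injectivity. If $\varphi=\mathcal A\varphi$, evaluation at $0$ gives $\Lambda(\mathcal G\varphi)=0$. On $[0,R]$, the function $\tilde U=\mathcal G\varphi$ then solves
$$-\Delta\tilde U=\varphi(0)+\mathcal I\tilde U .$$
After integration this is a linear Volterra equation, whose solution is determined by $\tilde U(0)$ and $\varphi(0)$. Its solutions are therefore spanned by $U_0$ and $r^2$. The condition $\tilde U(R)=0$ excludes $r^2$, and $\Lambda(\tilde U)=0$ then excludes $U_0$. Hence $\tilde U=0$ and $\varphi=0$. ∎

We also need the obstacle solution for $\varphi$ close to $f_0$ in $C[0,b]$. Since $I_{f_0}(R)=0$ and $f_0(R)<0$, the function $I_\varphi$ has a unique zero $R_\varphi$ near $R$, and $R_\varphi$ is Lipschitz in $\varphi$. Put
$$
U^0[\varphi](r)=\int_{\min(r,R_\varphi)}^{R_\varphi}\frac{I_\varphi(y)}{y^2}\,dy .
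$$
This function is $C^{1,1}$ and satisfies $-\Delta U^0[\varphi]=\varphi\,1_{r<R_\varphi}$. It is positive on $[0,R_\varphi)$: near $R$ because $\varphi<0$ there, and elsewhere because it is close to $U_0$. It is Lipschitz and nondecreasing in $\varphi$, and $\varphi\le f_0(R)/2<0$ on $[R_\varphi,b]$. Finally, $I_\varphi=O(\|\varphi-f_0\|_\infty)$ between $R$ and $R_\varphi$, so
$$
U^0[\varphi]=\mathcal G\varphi+O(\|\varphi-f_0\|_\infty^2)\quad\text{in }C[0,b]. \tag{3.2}
$$

## 4. Proof of Proposition 3

We solve (2.5) by Schauder's theorem. Let $C[0,\infty]$ be the space of continuous functions with a limit at infinity. For a small $\eta\le J/(2b)$, define the closed convex set
$$
\mathcal S=\Big\{\varphi\in C[0,\infty]:\ |\varphi-f_0|\le\eta\text{ on }[0,b],\quad|\varphi(r)-\varphi(\infty)|\le\frac{2J}r\text{ for }r\ge b\Big\}.
$$
It contains $f_0$. To $\varphi\in\mathcal S$ we associate
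$$f=\varphi+2\delta\log_+(r/b).$$

We fix $\eta$ first and then take $\delta$ small. Constants $C$ do not depend on $\eta,\delta,\varphi$. The symbol $o(1)$ refers to $\delta\to0$, uniformly on $\mathcal S$. The symbol $\mathfrak e$ denotes quantities that are uniformly exponentially small in $1/\delta$.

The definition of $\mathcal S$ gives
$$
|\varphi(\infty)+m|\le\frac m{25},\qquad\Big|f-2\delta\log\frac rb-\varphi(\infty)\Big|\le\frac{4J}r\quad(r\ge b/2). \tag{4.1}
$$

We use the following uniqueness principle twice.

**(U)** *Let $d$ be radial with $\Delta d=\tilde Vd$, where $\tilde V>0$ and $\tilde V\ge12/r^2$ for large $r$. Suppose that either $d$ is a solution on all of $\mathbb R^3$, or it is a solution on $r\ge b$ with $d(b)=0$. If $d=O(r^2)$, then $d=0$.*

Indeed, suppose $d\not\equiv0$. Since $(r^2d')'=r^2\tilde Vd$, after a change of sign we have $d,d'>0$ beyond the initial point. For large $r$,
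$$\big(r^{-6}(r^4d)'\big)'=r^{-2}(\tilde V-12r^{-2})d\ge0 .$$
This forces $d\gtrsim r^3$, a contradiction.

### Step 1. The logarithmic elliptic equation

Define $A\in(0,\delta/6)$ by $\delta\log(Ab^2)-6A=\varphi(\infty)$. By (4.1),
$$e^{-1.1m/\delta}\le A\le e^{-0.9m/\delta}.$$
Put
$$U_\pm=Ar^2e^{\pm a},\qquad a=\frac{5J}{\delta r}.$$
Note that $a\le0.1m/\delta$ for $r\ge b/2$, and $a\le0.05m/\delta$ for $r\ge b$.

**Claim.** *The equation $-\Delta U+\delta\log U=f$ has a unique positive radial solution with $U/r^2\to A$. It satisfies*
$$
U=U^0[\varphi]+o(1)\ \text{ on }[0,b],\qquad U_-\le U\le U_+\ \text{ for }r\ge\tfrac{3b}4,\qquad|U''|\le C\ \text{ on }[0,2b]. \tag{4.2}
$$

We have $\Delta U_\pm=Ae^{\pm a}(6\mp4a+a^2)$, so $|\Delta U_\pm-6A|\le CAae^{2a}\le\mathfrak e/r$ for $r\ge b/2$. With (4.1), this gives
$$
\pm(-\Delta U_\pm+\delta\log U_\pm-f)\ge\frac J{2r}\qquad(r\ge b/2). \tag{4.3}
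$$
Take smooth monotone cutoffs: $\chi$ rises from $0$ to $1$ on $[b/2,5b/8]$, and $\psi$ falls from $1$ to $0$ on $[5b/8,3b/4]$. For a small fixed $\omega>0$, set
$$
\overline U=U^0[\varphi+\omega]+\omega\psi+\chi U_+,\qquad\underline U=U^0[\varphi-\omega]+\chi U_-+(1-\chi)e^{-1/\delta^2}.
$$
For small $\delta$, depending on $\omega$, we have $0<\underline U\le\overline U$, and these functions are barriers:

- For $r\le5b/8$, we have $-\Delta\overline U+\delta\log\overline U\ge(\varphi+\omega)1_{r<R_{\varphi+\omega}}-o(1)\ge f$. For $r\ge5b/8$, use $\overline U\ge U_+$ and absorb $\omega\Delta\psi$ in (4.3).
- For $r<R_{\varphi-\omega}$, we have $-\Delta\underline U+\delta\log\underline U\le\varphi-\omega+C\delta\le f$. From there to $b/2$, the left side equals $-1/\delta$. For $r\ge b/2$, use $\underline U\le U_-$ and absorb the exponentially small cutoff error in (4.3).

The method of sub- and supersolutions on expanding balls gives a radial solution between the barriers. It is unique by (U), applied to the difference of two solutions. Since $\omega$ is arbitrary, the first two assertions of (4.2) follow.

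At a minimum point of $U$ we have $\delta\log U\ge\inf f\ge-C$. Hence $|\Delta U|\le C$ for $r\le2b$. As $U$ is radial, $|U''|\le C$ there. This proves the claim.

By (4.1) and (4.2), $\Delta U$ is bounded on $\mathbb R^3$. Put $V=\delta/U$. Then $V\ge12/r^2$ on $[b,\infty)$. For fixed $\delta$, compactness and uniqueness show that $U\in C^2_{\rm loc}$ and $V\in L^\infty(b,\infty)$ depend continuously on $\varphi$.

### Step 2. A linear problem outside the droplet

Let $\mathcal Lq=-r(q/r)''=-r^2\Delta(q/r^2)$. Its weak form is
$$\langle\mathcal Lq,\psi\rangle=\int(q'-q/r)(\psi'+\psi/r)\,dr,$$
and $|\langle\mathcal Lq,\psi\rangle|\le9\|q\|_Y\|\psi\|_Y$. If $f$ is $C^1$, applying $r\partial_r$ to the equation for $U$ gives
$$
\mathcal Lq[U]+Vq[U]=\tfrac r4(r^2f'-2\delta r). \tag{4.4}
$$
This motivates the following problem. Find $q\in Y$ and $s\in\mathbb R$ such that $q=q[U]$ on $[0,b]$ and
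$$
\mathcal L(q+\delta\mathcal Kq)+Vq=\frac{rp}4\quad\text{on }(b,\infty),\qquad p(r):=\int_0^rq-sr. \tag{4.5}
$$

**Claim.** *There is a solution, depending continuously on $\varphi$, with*
$$
\|q\|_Y\le C,\qquad|s|\le\mathfrak e,\qquad\sup_{r\ge b}|p|\le\tfrac32J,\qquad D(q)=\Lambda(U)+O(\delta). \tag{4.6}
$$

For $\psi\in H_0^1(b,\infty)$ with bounded support, write
$$
\mathcal B(q,p)[\psi]=\langle\mathcal L(q+\delta\mathcal Kq),\psi\rangle+\int_b^\infty\Big(Vq-\frac{rp}4\Big)\psi\,dr .
$$
We construct two approximate solutions $(q_i,p_i)$ with
$$
|\mathcal B(q_i,p_i)[\psi]|\le C\delta\big(\|\psi'\|_2+\|\sqrt V\psi\|_2\big), \tag{4.7}
$$
and then correct them.

*The first approximation carries the boundary value.* Since $U>0$, $|U''|\le C$ and $U(b)\le\mathfrak e$, we have $|U'(b)|\le C\sqrt{U(b)}$. With $\ell=U(b)^{2/3}$, it follows that $U\ge U(b)/2$ on $[b,b+\ell]$.

Let $q_1$ be the continuous function that equals $q[U]$ on $[0,b]$, is affine on $[b,b+\ell]$, and vanishes beyond. Let $p_1(r)=-\int_r^\infty q_1$ for $r\ge b$. Then $\|q_1\|_Y\le C$ and
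$$\int_b^\infty(q_1'^2+Vq_1^2)\le C\big(U(b)^{1/3}+\ell\big)\le\mathfrak e .$$
Also $p_1$ is exponentially small and supported in $[b,b+\ell]$. So (4.7) holds, the term $\delta\mathcal Kq_1$ being the only one that is not exponentially small.

*The second approximation carries the flux.* Let
$$\Pi(x)=\int_x^\infty e^{(x^4-y^4)/16}dy .$$
Then $0<\Pi<4/x^3$, $\Pi'=x^3\Pi/4-1<0$, and $\Pi''\in L^2(0,\infty)$. Put $r_*=(\delta/A)^{1/4}$ and $x=(r-b)/r_*$. For $r\ge b$, define
$$p_2=\Pi(x),\qquad q_2=\frac{x^3\Pi(x)}{4r_*},$$
and let $q_2=0$ on $[0,b]$. Then $p_2'=q_2-1/r_*$ and $\|q_2\|_Y\le Cr_*^{-3/2}$. By (4.2),
$$
\Big|Vq_2-\frac{rp_2}4\Big|=\frac{r\Pi}4\Big|\frac{Ar^2}U\Big(1-\frac br\Big)^3-1\Big|\le\frac{Ce^a\Pi}\delta,\qquad\frac1V\le\frac{e^ar^2}{r_*^4}.
$$
Consequently
$$
\int_b^\infty\frac1V\Big|Vq_2-\frac{rp_2}4\Big|^2dr\le\frac{Ce^{0.15m/\delta}}{\delta^2r_*}\le\mathfrak e,
$$
because $r_*\ge\delta^{1/4}e^{0.225m/\delta}$. So (4.7) holds again.

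*Correction.* Let $\mathcal H=\{h\in H^2(b,\infty):h'(b)=0\}$, with norm
$$\|h\|_{\mathcal H}^2=\int_b^\infty(h''^2+Vh'^2+h^2).$$
This norm dominates the $H^2$ norm uniformly in $\delta$, and is equivalent to it for fixed $\delta$. We extend $h'$ by zero to an element of $Y$. If $h$ has bounded support, integration by parts gives
$$
\mathcal B(h',h)[h']\ge(1-18\delta)\int h''^2+\int(V-r^{-2})h'^2+\frac18\int h^2+\frac b8h(b)^2\ge\frac18\|h\|_{\mathcal H}^2. \tag{4.8}
$$

We apply Lions' lemma [L, Ch. III]. It states that a bilinear form on $\mathcal H\times\mathcal H_0$, with $\mathcal H_0$ a subspace of $\mathcal H$, represents every bounded functional on $\mathcal H_0$, provided it is continuous in the first variable and coercive on $\mathcal H_0$. Take for $\mathcal H_0$ the functions of bounded support, and use the form $(h,\tilde h)\mapsto\mathcal B(h',h)[\tilde h']$. We obtain $h_1,h_2\in\mathcal H$ with
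$$\mathcal B(q_i+h_i',\,p_i+h_i)=0 .$$

For arbitrary $h\in\mathcal H$, inequality (4.8) holds in the limit $n\to\infty$ with the test functions $\chi_nh'$, where $\chi_n$ is a standard cutoff at scale $n$. Indeed, the only term with an unbounded coefficient equals
$$\tfrac18\int(r\chi_n)'h^2+\tfrac b8h(b)^2,$$
and dominated convergence applies. Therefore $h_i$ is unique and $\|h_i\|_{\mathcal H}\le C\delta$. The same estimate, applied to differences, shows that $h_i$ depends continuously on $\varphi$.

*Matching.* For $\lambda\in\mathbb R$, put
$$q=q_1+h_1'+\lambda(q_2+h_2'),\qquad p=p_1+h_1+\lambda(p_2+h_2),\qquad s=\lambda/r_* .$$
Then $p'=q-s$ on $(b,\infty)$. So (4.5) holds provided
$$
\lambda\big(\Pi(0)+h_2(b)+b/r_*\big)=\int_0^bq[U]-p_1(b)-h_1(b).
$$
This determines $\lambda$. By (4.2),
$$\int_0^bq[U]=\tfrac14b^3U(b)-\tfrac54\int_0^bUr^2dr=-J+O(\eta)+o(1).$$
Hence $\lambda\Pi(0)=-J+O(\eta)+o(1)$. Since $\Pi$ is decreasing, the bounds on $s$ and $p$ follow. Finally, $\|q-q_1\|_Y\le C\delta$, and integration by parts gives $D(q_1)=\Lambda(U)+O(\mathfrak e)$. This proves (4.6).

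### Step 3. The fixed point

Let $\zeta$ and $G$ be associated with this $q$ by (2.3) and (2.4). On $[0,b]$, define
$$
\Psi\varphi=\varphi(0)+\big(D(q)+2-s/\delta\big)+\mathcal IU-\delta G .
$$
By (3.2), (4.2) and (4.6),
$$\Psi\varphi=2+\mathcal A\varphi+O(\eta^2)+o(1)\quad\text{in }C[0,b].$$
Now define
$$
\Phi\varphi=(I-\mathcal A)^{-1}(\Psi\varphi-\mathcal A\varphi)\ \text{ on }[0,b],\qquad\Phi\varphi(r)=\Phi\varphi(b)+\int_b^r\frac{p+4\delta\zeta''}{y^2}\,dy\ \text{ for }r\ge b .
$$
By (3.1), $\Phi\varphi=f_0+O(\eta^2)+o(1)$ on $[0,b]$. By (4.6) and Lemma 4, $|p+4\delta\zeta''|\le2J$ for $r\ge b$. Choosing first $\eta$ and then $\delta$ small, we obtain $\Phi(\mathcal S)\subset\mathcal S$.

The map $\Phi$ is continuous by Steps 1 and 2. Its range is relatively compact, since $\Psi\varphi-\mathcal A\varphi$ is bounded in $C^{1/2}[0,b]$ and $|(\Phi\varphi)'|\le2J/r^2$ for $r>b$. Schauder's theorem gives a fixed point $\varphi$.

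At the fixed point, $\Psi\varphi=\varphi$ on $[0,b]$. Evaluating at $0$ gives $s=\delta(D(q)+2)$. Differentiating on $(0,b)$ and on $(b,\infty)$, and using (2.4), we find in both regions
$$
r^2f'=\int_0^rq-\delta r^2G'=p+2\delta r+4\delta\zeta''. \tag{4.9}
$$

It remains to show that $q=q[U]$ for $r>b$. Since $\mathcal L\mathcal Kq=-r\zeta''$, equations (4.4), (4.5) and (4.9) show that $d=(q[U]-q)/r^2$ solves $\Delta d=Vd$ with $d(b)=0$. As $\Delta U$ is bounded, $d=O(r^2)$. By (U), $d=0$.

Thus (2.5) holds and Lemma 5 applies. Finally, for nearby values of $\kappa$ the same $R$ and $b$ can be used, while $U_0$ and $(I-\mathcal A)^{-1}$ vary continuously. All smallness conditions are therefore locally uniform in $\kappa$. ∎

## 5. Proof of Theorem 1

From now on $\delta$ is fixed. The potential in the equation linearized at $u^*$ is
$$\mathbf V=\delta\,\mathbf e\otimes\mathbf e/u_1^* .$$
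It satisfies $|\mathbf V|\le C\rho^{-2}$ and $\mathbf V(\lambda x,\lambda^4t)=\lambda^{-2}\mathbf V(x,t)$.

A *forcing* is a family $F=(F_\alpha)_{|\alpha|\le2}$ of measurable vector functions. It acts on test functions by $\psi\mapsto\sum(-1)^{|\alpha|}\int F_\alpha\cdot\partial^\alpha\psi$. In particular, $\Delta H$ denotes the forcing $\psi\mapsto\int H\cdot\Delta\psi$. For an exponent $\sigma$, set
$$
\|F\|=\max_\alpha\ \sup\ \rho^{4-|\alpha|-\sigma}|F_\alpha|,\qquad Pv=\partial_tv+L\Delta^2v-L\Delta(\mathbf Vv).
$$

### 5.1. The linearized equation in the whole space

**Lemma 8.** *There are $\sigma\in(2,\frac52)$ and a finite-dimensional space $X_0\subset C_c^\infty(\mathbb R^3;\mathbb R^{N-1})$ with the following property. For $0<T\le1$ there is a linear map $F\mapsto v$ such that $v$ is continuous, $Pv=F$ on $\mathbb R^3\times(-T,0)$, and*
$$
|v|\le C\|F\|\rho^\sigma,\qquad v(x,-T)=T^{\sigma/4}v_0(x/T^{1/4}),\quad v_0\in X_0,\quad\|v_0\|_{C^1}\le C\|F\|.
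$$
*On each bounded set, $|v|+|\nabla v|\le CT^{1/4}\|F\|$. The constants do not depend on $T$.*

*Proof.* The scaling $v\mapsto\lambda^{-\sigma}v(\lambda x,\lambda^4t)$ preserves $P$ and the norm of the forcing. So, except for the last assertion, we may take $T=1$. The kernel of $\partial^\alpha e^{-tL\Delta^2}$ is $t^{-(3+|\alpha|)/4}K_\alpha(x/t^{1/4})$, with $K_\alpha$ a Schwartz function. Since $\mathbf V$ is bounded away from $t=0$, Duhamel's formula defines the evolution.

*Spectral splitting.* Let $X=\{v:\ v/\langle x\rangle^3\in C_0(\mathbb R^3)\}$, with the weighted supremum norm. For $0<\lambda<1$, define $\mathcal Mv_0=v(\lambda\,\cdot,-\lambda^4)$, where $Pv=0$ and $v(-1)=v_0$. On this time interval $|\mathbf V|\le C_\lambda\langle x\rangle^{-2}$. For $\|v_0\|_X\le1$, Gronwall's inequality and Duhamel's formula give
$$|v(x,-\lambda^4)|\le C_*\langle x\rangle^3+C_\lambda\langle x\rangle,$$
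with $C_*$ independent of $\lambda$. They also give local gradient bounds. Cutting off at a large radius, we see that $\mathcal M$ is a compact operator plus one of norm at most $2C_*\lambda^3$.

Fix $\lambda$ with $2C_*\lambda^3<\lambda^{5/2}$. The spectrum of $\mathcal M$ of modulus at least $\lambda^{5/2}$ then consists of finitely many eigenvalues of finite multiplicity. Choose $\sigma\in(2,\frac52)$ so that $\mathcal M_\sigma=\lambda^{-\sigma}\mathcal M$ has no spectrum on the unit circle. Let $\pi_+$ be its spectral projection for the exterior of that circle. It has finite rank. As $C_c^\infty$ is dense in $X$, there is a subspace $X_0\subset C_c^\infty$ that $\pi_+$ maps isomorphically onto its range.

*Choice of the datum.* For a solution of $Pv=F$, the functions $v_n=\lambda^{-n\sigma}v(\lambda^n\cdot,-\lambda^{4n})$ satisfy
$$v_{n+1}=\mathcal M_\sigma v_n+g_n,\qquad\|g_n\|_X\le C\|F\|,$$
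where $g_n$ depends linearly on $F$ alone. Choose $v_0\in X_0$ by the Lyapunov–Perron condition
$$\pi_+v_0=-\sum_{n\ge0}\mathcal M_\sigma^{-n-1}\pi_+g_n .$$
Geometric series in the two spectral subspaces give $\sup_n\|v_n\|_X\le C\|F\|$. Filling in the intermediate times,
$$
|v|\le C\|F\|\,\tau^{(\sigma-3)/4}\rho^3. \tag{5.1}
$$

*The bound for $|x|^4>\tau$.* Estimate (5.1) is the desired bound where $|x|^4\le\tau$. If $\tau<|x|^4\le1$, rescale so that $|x|=1$, which preserves (5.1), and apply Duhamel's formula from time $-1$. Up to the factor $C\|F\|$, the datum is bounded by $\langle\cdot\rangle^3$, and at time $-\tau'$ we have
$$
|\mathbf Vv|\lesssim\tau'^{-1/4}\langle\cdot\rangle,\qquad|F_\alpha|\lesssim\tau'^{(\sigma-4+|\alpha|)/4}\quad(|\alpha|\le1),\qquad|F_\alpha|\lesssim\langle\cdot\rangle\quad(|\alpha|=2).
$$
Each resulting time integral has the form $\int_\tau^1(\tau'-\tau)^{-a_1}\tau'^{-a_2}d\tau'$, with $a_1,a_2\ge0$ and $a_1+a_2\le3/4$. These integrals are bounded uniformly in $\tau$, which gives the claim. For $|x|>1$, the same computation without rescaling gives $|v|\le C\|F\|\langle x\rangle$, because $v_0$ is bounded.

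Finally, on $(-T,0)$ we now know that $|\mathbf Vv|\le C\|F\|\rho^{\sigma-2}$. Duhamel's formula for $v$ and $\nabla v$ involves integrals of the same form over an interval of length at most $T$. The datum is $O(T^{1/4}\|F\|)$ in $C^1$. This gives the last assertion. ∎

### 5.2. The linearized equation in $\Omega$

Assume $x_0=0$ and $B_{6r_0}\subset\Omega$. For $j=1,3,4$, let $\chi_j\in C_c^\infty(B_{(j+1)r_0};[0,1])$ equal $1$ on $B_{jr_0}$, with $|\nabla\chi_j|\le C/r_0$. Let $\Delta_N$ be the Neumann Laplacian. Equations in $\Omega$ are understood weakly, with test functions in the domain of $\Delta_N^2$. Constants may depend on $r_0$, but not on $T$.

Given a forcing $F$ on $\Omega\times(-T,0)$, let $v_{\rm in}$ be the solution from Lemma 8 with forcing $(\chi_3F_\alpha)$. Let $v_{\rm out}$ solve the Neumann problem for $\partial_t+L\Delta^2$ with zero datum and forcing $((1-\chi_3)F_\alpha)$.

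The latter forcing is bounded by $C\|F\|$ in the dual of $\operatorname{dom}\Delta_N$. By the spectral theorem, $e^{-tL\Delta_N^2}$ maps this dual into $L^2$ with norm $O(t^{-1/2})$, and into $H^2$ with norm $O(t^{-1})$. Agmon's inequality $\|v\|_\infty\le C\|v\|_2^{1/4}\|v\|_{H^2}^{3/4}$ then gives the integrable bound $O(t^{-7/8})$ into $C(\overline\Omega)$. Hence $v_{\rm out}$ is continuous and
$$|v_{\rm out}|\le CT^{1/8}\|F\|.$$
In $B_{3r_0}$ it solves the homogeneous equation with zero datum. By interior estimates, its derivatives obey the same bound in $B_{2r_0}$.

Set $\mathcal RF=\chi_4v_{\rm in}+(1-\chi_1)v_{\rm out}$. Then $P\mathcal RF=F+\mathcal EF$, where
$$
\mathcal EF=L[\Delta^2,\chi_4]v_{\rm in}-L[\Delta,\chi_4](\mathbf Vv_{\rm in})-L[\Delta^2,\chi_1]v_{\rm out}-L\Delta\big((1-\chi_1)\mathbf Vv_{\rm out}\big).
$$
By Leibniz' rule, $\mathcal EF$ is a forcing whose coefficients vanish on $B_{r_0}$. They involve only $v_{\rm in}$, $\nabla v_{\rm in}$, $v_{\rm out}$, and the restriction of $\nabla v_{\rm out}$ to $B_{2r_0}$. With $\nu=\frac18(1-\frac2\sigma)>0$, we therefore have
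$$
\|\mathcal EF\|\le CT^{1/8}\|F\|,\qquad|\mathcal RF|\le C\min(\rho^\sigma,T^{1/8})\|F\|\le CT^\nu\rho^2\|F\|. \tag{5.2}
$$

### 5.3. The nonlinear problem

Replace $\bar c$ by $e^{\omega\Delta_N}\big((1-\omega)\bar c+\omega\mathbf 1/N\big)$ with $\omega$ small. This changes $\bar c$ arbitrarily little in $H^1$. It makes $\bar c$ smooth and strictly positive, and places it in the domain of every power of $\Delta_N$. Let $\bar u$ be the corresponding function in the variables of (2.1), and set
$$u^a=\chi_1u^*+(1-\chi_1)\bar u .$$
For small $r_0$ and $T$, convexity shows that $u^a$ takes values in a fixed compact subset of $\mathcal O$. Also $u_1^a\asymp\rho^2$. Since $u^*$ and $\nabla u^*$ are bounded near the singularity,
$$\|u^a(-T)-\bar u\|_{H^1}\le C'r_0^{1/2},$$
with $C'$ independent of $r_0$ and $T$. Fix $r_0$ so that this is as small as required.

The residual of $u^a$ in (2.1) is $E=E_0+L\Delta\big(\mathcal N(u^a)-\mathcal N(0)\big)$, where
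$$E_0=-\partial_tu^a+L\Delta(-\Delta u^a+\delta\,\mathbf e\log u_1^a).$$
By Proposition 3, $E_0$ is bounded and vanishes on $B_{r_0}$. Moreover
$$|\mathcal N(u^a)-\mathcal N(0)|\le C\rho^2(1+|\log\rho|)\le C\rho^{\sigma-2}.$$
Thus $\|E\|\le C_E$, uniformly in $T$.

Write $\mathbf f(u)=\delta\,\mathbf e\log u_1+\mathcal N(u)$ and
$$Q(v)=\mathbf f(u^a+v)-\mathbf f(u^a)-\mathbf Vv .$$
Then $u=u^a+\mathcal RF$ solves (2.1) if
$$
F=E-\mathcal EF+L\Delta Q(\mathcal RF). \tag{5.3}
$$
We have $Q(0)=0$. Since $1/u_1^a-1/u_1^*$ is bounded,
$$|Q'(v)|\le C(1+\rho^{-4}|v|)$$
whenever $|v|/\rho^2$ is small. For $\|F\|,\|\tilde F\|\le2C_E$ and small $T$, (5.2) now gives
$$
|Q(\mathcal RF)-Q(\mathcal R\tilde F)|\le CT^\nu\rho^{\sigma-2}\|F-\tilde F\| .
$$
So the right side of (5.3) is a contraction of the ball $\|F\|\le2C_E$ when $T$ is small. Let $F$ be its fixed point and $u=u^a+\mathcal RF$.

By (5.2), $u_1\asymp\rho^2$, and $u$ stays in a compact subset of $\mathcal O$. This is (1.4). On each interval $[-T,t_1]$ with $t_1<0$, the function $u$ is a continuous mild solution with values in a compact set on which $\mathbf f$ is smooth. Standard parabolic regularity shows that $u$ is smooth on $\overline\Omega\times(-T,0)$ and continuous into $H^1$ at $t=-T$.

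By Lemma 8, $u(-T)-u^a(-T)=\chi_4v_{\rm in}(-T)\to0$ in $C^1$ as $T\to0$. Thus $u(-T)$ is as close to $\bar u$ in $H^1$ as required. Starting at a slightly later time gives smoothness up to the initial time. Translating time and returning to the original variables proves Theorem 1. ∎
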